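\documentclass[reqno,centertags,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{A sharp a priori bound for Benjamin-Ono type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Real valued solutions of
$$u_t-|D|^{\alpha}u_x+uu_x=0,\qquad 1<\alpha<2,$$
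on the line are shown to obey a global a priori bound in $H^s(\R)$ for
$-\frac{\alpha}{2}\le s<0$. No such bound holds for $s<-\frac\alpha2$.
It follows that the Cauchy problem is globally well-posed for all
$s>-\frac34(\alpha-1)$, with or without a low frequency condition.
For $-\frac\alpha2\le s<0$ all data have global weak solutions, and the flow map
extends continuously to a dense $G_\delta$ subset of $H^s(\R)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}
This paper is concerned with real valued solutions of
\begin{equation}\label{eq:bo}
\begin{split}
u_t-|D|^{\alpha}u_x+uu_x&=0\quad\text{in }\R\times\R\\
u(0)&=u_0
\end{split}
\end{equation}
where $1<\alpha<2$ and $u_0$ lies in a Sobolev space of negative order.

Herr \cite{H05} solved \eqref{eq:bo} by contraction in
$H^s\cap\dot H^{-\omega}$, $\omega=\frac1\alpha-\frac12$, locally in time for
$s>-\frac34(\alpha-1)$ and globally for $s\ge0$. By the examples of Molinet,
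Saut and Tzvetkov \cite{MST01}, that method needs a low frequency condition.
The condition was removed by Herr, Ionescu, Kenig and Koch \cite{HIKK10}, who
proved global well-posedness in $L^2$, and by Ai and Liu \cite{AL24}, who proved
local well-posedness in $H^s$ for $s>-\frac34(\alpha-1)$. See also \cite{MZ26}
for unconditional uniqueness in $L^2$. We are not aware of a global result for
$s<0$, or of an existence result for $s\le-\frac34(\alpha-1)$.

Here we determine the range in which the $H^s$ norm can be controlled: it is
$s\ge-\frac\alpha2$, endpoint included. Our bound is global in time, so the local
theorems of \cite{H05,AL24} become global in their whole range. Down to
$s=-\frac\alpha2$ we obtain global weak solutions for all data and continuous
dependence for generic data. Below this exponent the flow map is nowhere
continuous.

The exponent $-\frac\alpha2$ joins the thresholds of the two integrable cases.
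The Korteweg-de Vries equation ($\alpha=2$) is well-posed in $H^{-1}$
\cite{KV19} and ill-posed below \cite{M11,C26}. Earlier a priori bounds for it
are due to Liu \cite{L15} for $s\ge-\frac45$, and to Buckmaster and Koch
\cite{BK15} for $s=-1$ by means of the Miura map. The Benjamin-Ono equation
($\alpha=1$) is well-posed for $s>-\frac12$ \cite{KLV24}. For $1<\alpha<2$ no
integrable structure is available. We use instead that wave packets of
\eqref{eq:bo} are governed by a cubic Schr\"odinger equation which is
defocusing, because
\begin{equation}\label{eq:gamma}
\gamma:=\frac1{1+\alpha}-\frac1{2^{1+\alpha}-2}>0\qquad\text{for }\alpha>1 .
\end{equation}
This sign is known from the stability theory of small periodic waves \cite{J13}.

We exploit it by the method which Ifrim and Tataru \cite{IT23,IT24} developed for
cubic equations, see also \cite{IMT26}. It combines density-flux identities with
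correction terms in the spirit of \cite{CKSTT03}, interaction Morawetz estimates
as in \cite{PV09}, and bilinear bounds which are uniform under translations.
Sections \ref{sect:prep} and \ref{sect:bil} adapt this method to the quadratic
nonlinearity. The other ingredient is the removal, scale by scale, of the mean
flow generated by higher frequencies (Section \ref{sect:apr}). A wave of
frequency $M$ and $L^2$ norm $\beta$ carries a mean flow of $L^1$ norm about
$M^{-\alpha}\beta^2$, and this is the origin of the exponent $-\frac\alpha2$.

\section{Notation and Definition of the Spaces}\label{sect:not}
All initial data are real valued. Put $p(\xi)=\xi|\xi|^\alpha$ and
$L=|D|^\alpha\partial_x$. By \cite{HIKK10}, each $u_0\in H^\infty$ gives rise to a
unique solution $\cS(u_0)\in C(\R,H^\infty)$. We call these the \emph{smooth
solutions}. They conserve $\|u\|_{L^2}$ and the energy
$\frac12\||D|^{\alpha/2}u\|_{L^2}^2-\frac16\int u^3$. The equation is invariant
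under $(t,x)\mapsto(-t,-x)$, so we only discuss positive times, and under
\begin{equation}\label{eq:scale}
u\mapsto u_{(\lambda)}(t,x)=\lambda^{-\alpha}u(\lambda^{-1-\alpha}t,\lambda^{-1}x).
\end{equation}

Space-time norms and the integrals $\iint$ are taken over $[0,T]\times\R$, and
$\|\cdot\|_r$ is the $L^r_{tx}$ norm. We write $v^y(t,x)=v(t,x-y)$. The notation
$F\preceq G$ means that $|F|\le\nu*G$ for a positive measure $\nu$ in $x$ of
bounded mass. The letters $M,N$ denote dyadic numbers. Let $\chi$ be smooth and
even, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. We set
$\psi=\chi-\chi(2\,\cdot)$, $P_{\le N}=\chi(D/N)$ and $P_N=\psi(D/N)$.

\begin{definition}
As in \cite{H05}, $H^{(s,\omega)}$ is the completion of the Schwartz space in the
norm $\|\lb\xi\rb^{s+\omega}|\xi|^{-\omega}\widehat u\|_{L^2}$, where
$\omega=\frac1\alpha-\frac12$.
\end{definition}

\begin{definition}
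Fix smooth cutoffs $\psi_+$, supported in $[\frac14,4]$ and equal to $1$ on
$[\frac12,2]$, and $\psi_-$, supported in $[-5,\frac18]$ and equal to $1$ on
$[-4,\frac1{16}]$. With $P_N^\pm=\psi_\pm(D/N)$ let
$$Y_N(v)=N^{\frac\alpha2-1}\sup_y\|\partial_x(P_N^+v\,P_N^-v^y)\|_2
+N^{-\frac\alpha2}\|P_N^+v\|_6^3 .$$
\end{definition}

On $\R^k$ we write $\sigma=\sum\xi_j$, $\Omega=\sum p(\xi_j)$ and
$\xi_{ij}=\xi_i+\xi_j$. A symbol $m$ defines the multilinear expression
$$m[v_1,\dots,v_k](x)=(2\pi)^{-\frac k2}\int e^{ix\sigma}m(\xi)
\prod_{j=1}^k\widehat v_j(\xi_j)\,d\xi,\qquad m[v]=m[v,\dots,v].$$

\begin{definition}
$\cA$ is the class of symbols which locally agree with Fourier transforms of finite
measures. $\cA^1$ consists of the $C^1$ symbols in $\cA$ with gradient in $\cA$.
\end{definition}

Both classes are algebras. They are stable under linear substitutions and, by
Wiener's lemma, under division by nonvanishing elements. If $m\in\cA$ has compact
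support, then
\begin{equation}\label{eq:rep}
m[v_1,\dots,v_k]=\int v_1^{y_1}\cdots v_k^{y_k}\,d\nu(y)
\end{equation}
with a finite measure $\nu$, whose total variation is the \emph{Wiener norm} of
$m$. We use \eqref{eq:rep} without comment to apply H\"older's inequality and to
insert multipliers. Taylor's formula with integral remainder shows:
\begin{equation}\label{eq:taylor}
\parbox{0.85\textwidth}{If $m\in\cA^1$ vanishes where the independent linear forms
$l_1,\dots,l_r$ do, then locally $m=\sum l_jm_j$ with $m_j\in\cA$.}
\end{equation}
Since $\alpha>1$, the class $\cA^1$ contains $|\xi|^\alpha$ and
$$\fp(\xi_1,\xi_2)=\frac{p(\xi_1)+p(\xi_2)}{\xi_1+\xi_2}
=\int_0^1p'\big(\theta\xi_1-(1-\theta)\xi_2\big)\,d\theta .$$
This symbol is smooth for $\xi_1\xi_2<0$. If $\xi_1,\xi_3>0>\xi_2,\xi_4$ and
$\sigma=0$, then $\fp(\xi_1,\xi_2)$ and $\fp(\xi_3,\xi_4)$ are the means of $p'$
over two intervals which differ by a shift of $\xi_{14}$. Hence
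\begin{equation}\label{eq:res}
\fp(\xi_1,\xi_2)-\fp(\xi_3,\xi_4)=\xi_{14}\,h,\qquad\Omega=\xi_{12}\xi_{14}\,h,
\end{equation}
where $h$ is smooth and positive, and $h(\xi,-\xi,\xi,-\xi)=p''(\xi)$.

\section{Main Results}\label{sect:main}
Throughout, $1<\alpha<2$. The central result is the following estimate.

\begin{theorem}\label{thm:apriori}
Let $-\frac\alpha2\le s<0$ and $\theta>0$. There is $C=C(\alpha,s,\theta)$ such
that all smooth solutions satisfy
\begin{equation}\label{eq:apriori}
\|u(t)\|_{H^s}\le C\lb t\rb^{\theta}
\big(1+\|u_0\|_{H^s}\big)^{\frac{2\alpha}{\alpha-1}}\|u_0\|_{H^s},\qquad t\in\R .
\end{equation}
\end{theorem}

For $s>-\frac34(\alpha-1)$ we combine it with two local theorems. By
\cite[Theorem 1.1]{AL24}, \eqref{eq:bo} is locally well-posed in $H^s$. By
scaling, this means that on each ball of $H^s$ the map $\cS$ extends continuously
with values in $C([-T,T],H^s)$, where $T>0$ depends on the radius. By
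\cite[Theorem 3.2]{H05} the same holds in $H^{(s,\omega)}$, with an analytic flow
map and with uniqueness in the Fourier restriction norm space used there.

\begin{theorem}\label{thm:global}
Let $-\frac34(\alpha-1)<s<0$ and $T>0$.
\begin{enumerate}
\item $\cS$ extends to a continuous map $H^s\to C([-T,T],H^s)$.
\item For real $u_0\in H^{(s,\omega)}$ the solution of \cite{H05} exists on
$[-T,T]$, and the flow map $H^{(s,\omega)}\to C([-T,T],H^{(s,\omega)})$ is real
analytic.
\end{enumerate}
\end{theorem}

The local theorems play no role in the other results. By a \emph{weak solution} we
mean a distributional solution in $C(\R,H^s)\cap L^2_{\rm loc}(\R^2)$. The space
$C(\R,H^s)$ carries the topology of locally uniform convergence.

\begin{theorem}\label{thm:weak}
Let $-\frac\alpha2\le s<0$.
\begin{enumerate}
\item Every $u_0\in H^s$ has a global weak solution satisfying \eqref{eq:apriori}.
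\item There is a dense $G_\delta$ set $\mathcal G\subset H^s$ containing
$H^\infty$ such that $\cS$ extends to a continuous map $\mathcal G\to C(\R,H^s)$.
Its values are weak solutions.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:apriori} and Theorem \ref{thm:weak}\,(2) fail for every smaller
$s$.

\begin{theorem}\label{thm:ill}
Let $s<-\frac\alpha2$. There is $\zeta\in C_0^\infty(\R)$ such that for every
$u_0\in H^s$ one finds smooth solutions $u_j$ and times $t_j\to0$ with
$u_j(0)\to u_0$ in $H^s$ and $\int\zeta u_j(t_j)\,dx\to\infty$.
\end{theorem}

\begin{remark}
We do not prove well-posedness for all data when
$-\frac\alpha2\le s\le-\frac34(\alpha-1)$. Whether one can take $\mathcal G=H^s$
in this range remains open, and we make no claim about uniqueness among all weak
solutions.
\end{remark}

\section{Preparatory Lemmata}\label{sect:prep}
This section and the next deal with frequencies of order one. We use two dyadic
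constants which depend only on $\alpha$. The small constant $\delta\le\frac18$ is
fixed in Section \ref{sect:bil}. Then $K\ge2^{22}/\delta$ is fixed in Lemma
\ref{lem:Z}. We put $\delta_1=\delta/256$. Implicit constants may depend on
$\delta$ and $K$, but never on $T$. Define
$$\Theta_M(\xi_1,\xi_2)=\psi\Big(\frac{\xi_1-\xi_2}{2M}\Big)\chi\Big(\frac{K\sigma}{M}\Big),
\qquad n_N=1-\sum_{M\ge KN}\Theta_M .$$
Thus $n_N[u]$ is $u^2$ without the interactions in which two high frequencies
produce a much lower one. The symbol $n=n_1$ is smooth. It equals $1$ for
$|\xi_1-\xi_2|\le K$ and vanishes for $|\xi_1-\xi_2|\ge4K\max\{1,|\sigma|\}$.

We study real functions $v\in C^1([0,T],H^\infty)$ with
\begin{equation}\label{eq:v}
(\partial_t-L)v+\tfrac12\partial_xn[v]=f .
\end{equation}
For a symmetric symbol $m$ on $\R^k$,
\begin{equation}\label{eq:dt}
\partial_tm[v]=i(\Omega m)[v]-i(\cN m)[v]+k\,m[v,\dots,v,f],
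\end{equation}
where
$$\cN m=\frac1{k+1}\sum_{1\le i<j\le k+1}\xi_{ij}\,n(\xi_i,\xi_j)\,
m\big(\xi_{ij},(\xi_l)_{l\ne i,j}\big).$$
The operator $\cN$ preserves compact support and maps even symbols to odd ones.

Let $\cQ$ be the space of smooth, real, even, symmetric symbols on $\R^2$ which are
supported in $[-8,8]^2$ and constant on $[-\delta,\delta]^2$. In each dimension
$k\le8$ let
$$U=\big\{\max|\xi_j|\ge\delta/20,\ |\sigma|\le\delta/1000\big\}.$$
On $U$ the two largest moduli $|\xi_j|$ exceed $\delta_1$, and all moduli can be
equal only if $k$ is even. A point is called \emph{singular} if all its moduli,
with at most one exception, are equal.

\begin{lemma}\label{lem:div}
For $q\in\cQ$ there are real, even, symmetric, compactly supported
$b_k,\phi_k\in\cA^1$ on $\R^k$, $k=3,4$, and a symbol $r$ on $\R^4$ such that
\begin{equation}\label{eq:div}
\Omega b_3-\sigma\phi_3=\cN q,\qquad\Omega b_4-\sigma\phi_4=\cN b_3+r .
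\end{equation}
They depend linearly on $q$, with bounds involving an absolute number of
derivatives of $q$, and have the following properties.
\begin{enumerate}
\item $b_3,b_4,r,\cN b_4$ are supported in $U$. We have $\min|\xi_j|\le9$ on the
support of $b_3$ and $\min|\xi_j|>\delta_1$ on that of $b_4$. If $q=0$ on
$[-c,c]^2$ with $c\ge\delta$, then $b_k=\phi_k=0$ for $\max|\xi_j|\le c/10$.
\item $r$ is a finite sum of symbols in $\cA$ supported near nonsingular points,
and of symbols $\xi_{ij}\xi_{kl}m$, where $m\in\cA$ is supported near a point with
$\xi_i=-\xi_j=\xi_k=-\xi_l$.
\item $\phi_3=0$ near $\pm(\xi,\xi,-2\xi)$ for $\xi\ge\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve \eqref{eq:div} on convex patches of diameter less than $10^{-5}\delta$ and
glue with a fixed partition of unity. Then we symmetrize and take even parts. The
local solutions vanish on each patch on which $\cN q$, respectively $\cN b_3$,
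does. This will give (1).

Consider the first equation. Where $\max|\xi_j|\le\delta/2$ we have
$\cN q=\frac23q(0)\sigma$ and take $b_3=0$. Near points with $\sigma\ne0$ we also
take $b_3=0$ and divide by $\sigma$. If $\sigma=0$ and $\xi_1\xi_2\xi_3\ne0$, then
$\Omega\ne0$, and we take $b_3=\cN q/\Omega$, $\phi_3=0$. Up to permutations, the
points $(\xi,-\xi,0)$ remain. As $\cN q$ is odd and symmetric, it vanishes on this
line. So locally $\cN q=\sigma m_1+\xi_3m_2$ with smooth $m_1,m_2$. Writing
$\fp=\fp(\xi_1,\xi_2)$, we have $\Omega=\fp\sigma+\xi_3(|\xi_3|^\alpha-\fp)$, and we
take
$$b_3=\frac{m_2}{|\xi_3|^\alpha-\fp}=-\frac{m_2}{\fp}+|\xi_3|^\alpha\frac{b_3}{\fp},
\qquad\phi_3=\fp b_3-m_1 .$$
In particular, $b_3\in C^\infty+|\xi_3|^\alpha\cA^1$ near this line, and $b_3$ is
smooth off the coordinate planes.

In the second equation we divide by $\sigma$ near points with $\sigma\ne0$, and put
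$r=-\cN b_3$ near nonsingular points. Up to permutations, the singular points with
$\sigma=0$ are $(\xi,\xi,\xi,-3\xi)$, where we divide by $\Omega\ne0$, and
$(\xi,-\xi,\xi,-\xi)$. Near the latter,
$$\cN b_3=m_0+\sum\xi_{ij}|\xi_{ij}|^\alpha m_{ij},\qquad m_0\in C^\infty,\quad m_{ij}\in\cA^1,$$
where the sum runs over the four pairs of opposite sign. If $k,l$ are the remaining
indices, then
$$\xi_{ij}|\xi_{ij}|^\alpha=\sigma|\xi_{ij}|^\alpha
-\xi_{ij}\xi_{kl}\operatorname{sgn}(\xi_{ij})|\xi_{ij}|^{\alpha-1},$$
so these terms go into $\phi_4$ and $r$. Being odd and symmetric, $\cN b_3$ vanishes
on the planes $\xi_{12}=\xi_{34}=0$ and $\xi_{14}=\xi_{23}=0$, which span
$\{\sigma=0\}$. Hence $m_0|_{\sigma=0}$ vanishes to second order on their
intersection. Thus $m_0$ is a combination, with smooth coefficients, of $\sigma$,
$\xi_{12}\xi_{34}$, $\xi_{14}\xi_{23}$ and $\xi_{12}\xi_{14}$. By \eqref{eq:res} the
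last of these is such a combination of $\Omega$ and $\sigma$.
\end{proof}

The next lemma is where \eqref{eq:gamma} enters.

\begin{lemma}\label{lem:sign}
Let $q\in\cQ$, $Q(\eta)=q(\eta,-\eta)$ and $\delta\le\xi\le7$. Assume that
$Q(\xi)=0$ and that $Q$ vanishes near $0$ and near $2\xi$. Then
\begin{align*}
\phi_3-p'(\xi)b_3&=0&&\text{at }(\xi,-\xi,0)\text{ and }\pm(\xi,\xi,-2\xi),\\
\phi_4-p'(\xi)b_4&=\tfrac\gamma6\,\xi^{1-\alpha}Q'(\xi)&&\text{at }(\xi,\xi,-\xi,-\xi).
\end{align*}
\end{lemma}

\begin{proof}
We have $n=1$ at all points which occur. Since $q$ is even and symmetric,
$q(\xi_1,\xi_2)=Q(\frac{\xi_1-\xi_2}2)+O(\sigma^2)$. Therefore
$$\cN q=\tfrac13\sum_j(\sigma-\xi_j)\,Q(\xi_j-\tfrac\sigma2)+O(\sigma^2).$$
At both $(\xi,-\xi,0)+(t_1,t_2,t_3)$ and $(\xi,\xi,-2\xi)+(t_1,t_2,t_3)$ this equals
$\frac13\xi Q't_3+O(|t|^2)$, where $Q'=Q'(\xi)$. At the first point, comparison of the
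linear terms in \eqref{eq:div} gives
$$\phi_3=p'(\xi)b_3=-\tfrac13\xi Q'.$$
At the second point $\phi_3=0$ and $\Omega=-\Delta$ with
$\Delta=(2^{1+\alpha}-2)\xi^{1+\alpha}$, so that
$b_3=-\xi Q't_3/(3\Delta)+O(|t|^2)$. This proves the first claim.

Now evaluate the second equation in \eqref{eq:div} at
$(\xi+t,\xi+t,-\xi+t,-\xi+t)$, where $r=O(t^2)$. There are four pairs with
$\xi_{ij}=2t$ and two pairs with $\xi_{ij}=\pm2\xi+2t$. Up to $o(t)$ we obtain
\begin{align*}
4t\big(p'(\xi)b_4-\phi_4\big)
&=\frac14\Big(-4\cdot2t\cdot\frac{\xi Q'}{3p'(\xi)}
+2\cdot2\xi\cdot\frac{2t\xi Q'}{3\Delta}\Big)
=-\frac23\,t\,\gamma\,\xi^{1-\alpha}Q' .\qedhere
\end{align*}
\end{proof}

Fix a dyadic $K_1$ such that all symbols of Lemma \ref{lem:div}, including
$\cN b_4$, are supported in $\{\max|\xi_j|<K_1\}$. Let
$$H=\sum_{\delta_1\le N\le K_1}P_N,\qquad Y=\sum_{\delta_1\le N\le K_1}Y_N(v),
\qquad\|P_{\le K_1}v\|_{L^\infty_tL^2_x}\le\eps\le1 .$$
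Let $|\eta_2|\le|\eta_1|$ and $\delta_1<|\eta_1|<K_1$, and let $w_j=a_j(D)v$ with
smooth cutoffs $a_j$ to small neighborhoods of $\eta_j$. Then, uniformly in $y$,
\begin{equation}\label{eq:basic}
\begin{gathered}
\|w_j\|_\infty\lesssim\eps,\qquad\|w_1\|_6^3\lesssim Y,\\
\|w_1w_2^y\|_2\lesssim Y\ \text{ if }|\eta_1|\ne|\eta_2|,\qquad
\|\partial_x(w_1w_2^y)\|_2\lesssim Y\ \text{ if }\eta_1=-\eta_2 .
\end{gathered}
\end{equation}
For the third bound, conjugate the factors so that $\eta_1>0\ge\eta_2$. The spectrum
of the product then stays away from $0$.

\begin{lemma}\label{lem:multi}
Let $3\le k\le8$, and let $m\in\cA$ be supported near a point $\eta\in U$ with
$\max|\eta_j|<K_1$. The following holds even if the $k$ copies of $v$ in $m[v]$ are
translated independently.
\begin{enumerate}
\item If $k\ge4$ and $\eta$ is not singular, then $\|m[v]\|_1\lesssim\eps^{k-4}Y^2$.
\item Let $k\ge5$ and let $\eta$ be singular. Put $Y_*=\|a(D)v\|_6^3\lesssim Y$, where
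$a$ is a cutoff to a neighborhood of the repeated modulus. Then
$\|m[v]\|_1\lesssim\eps^{k-6}Y_*^2$ if all moduli are equal, and
$\|m[v]\|_1\lesssim\eps^{k-5}YY_*$ otherwise.
\item If $k\le4$, then $m[v]\preceq|Hv|^2$. Moreover $|m[v]|\le\Phi\sqrt e$ with
$\|\Phi\|_2\lesssim Y$ and $e\preceq|Hv|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\eta_1|\ge\dots\ge|\eta_k|$, so that $|\eta_2|>\delta_1$. We use
\eqref{eq:rep} and \eqref{eq:basic}, and place all factors not mentioned in
$L^\infty$. In (1) we place the pairs $(1,k-1)$ and $(2,k)$ in $L^2$. In (2) we place
either six factors in $L^6$, or the exceptional factor together with one other in
$L^2$ and three factors in $L^6$. In (3) the first two factors are dominated by
$|Hv|$, which gives the first claim. For the second, the product of all factors but
the second is in $L^2$: either $|\eta_1|>|\eta_k|$, or $k=4$ and we have three factors
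in $L^6$. Now apply the Cauchy-Schwarz inequality in \eqref{eq:rep}.
\end{proof}

Given a decomposition $f=f'+f''$, we measure the forcing by
\begin{equation}\label{eq:F}
\cF=\eps\|f'\|_1+Y\|P_{\le K_1}f''\|_2
+\sup_y\big\|P_{\le32}f''\,\big(|P_{\le32}v^y|+|Hv^y|^2\big)\big\|_1 .
\end{equation}

\begin{lemma}\label{lem:flux}
For $q\in\cQ$ let $\rho=(q+b_3+b_4)[v]$ and $F=(\fp q+\phi_3+\phi_4)[v]$. Then
$$\partial_t\rho=\partial_xF+R,\qquad\|\rho\|_{L^\infty_tL^1_x}\lesssim\eps^2,
\qquad\|R\|_1\lesssim Y^2+\cF .$$
\end{lemma}

\begin{proof}
By \eqref{eq:dt} and \eqref{eq:div},
$$R=i(r-\cN b_4)[v]+2q[v,f]+3b_3[v,v,f]+4b_4[v,v,v,f].$$
The first term is $O(Y^2)$ in $L^1$, by Lemma \ref{lem:div}\,(2), Lemma
\ref{lem:multi} and \eqref{eq:basic}. The contribution of $f'$ is
$O(\eps\|f'\|_1)$.

It remains to treat $f''$. The last term in \eqref{eq:F} controls $q[v,f'']$ and the
part of $b_3$ where all moduli are at most $32$. In the rest of $b_3$, one modulus is
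at most $9$ and the other two are at least $20$. If $f''$ carries the low frequency,
we use the last term in \eqref{eq:F} again. Otherwise we place $f''$ and the product
of the two copies of $v$ in $L^2$. In $b_4$ we place $f''$ in $L^2$ and the other
factors in $L^6$.
\end{proof}

Finally, we write the omitted interactions as a derivative along the linear flow.

\begin{lemma}\label{lem:Z}
If $K$ is large enough, there is a fixed real polynomial expression $Z$ in $v$, with
spectrum in $[-\frac2K,\frac2K]$, such that
$$(\partial_t-L)Z=-\tfrac12\partial_x\Theta_1[v]+\partial_xG+R .$$
Here $Z\preceq|Hv|^2$ and $\|R\|_1\lesssim Y^2+\cF$, and $|G|\le\Phi\sqrt e$ with
$\|\Phi\|_2\lesssim Y$ and $e\preceq|Hv|^2$.
\end{lemma}

\begin{proof}
For $j\ge-1$ let
$q_j=-\frac12\psi(\frac{\xi_1-\xi_2}2)\chi(8\sigma)\fp^{-j-1}\in\cQ$. Let
$\rho_j,F_j,R_j$ be given by Lemma \ref{lem:flux}, and denote by $\rho_j',F_j'$ the
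cubic and quartic parts of $\rho_j,F_j$. Put
$$Z=\sum_{j\ge0}|D|^{j\alpha}\chi(KD)\rho_j .$$
The relevant derivatives of $q_j$ are $O(C^j)$, and the Wiener norm of
$|\xi|^{j\alpha}\chi(K\xi)$ is $O((CK^{-\alpha})^j)$, with $C$ independent of $K$. So
all series converge for large $K$. Since $\fp q_j=q_{j-1}$, the quadratic terms in
$(\partial_t-L)Z$ telescope to
$\partial_x\chi(KD)q_{-1}[v]=-\frac12\partial_x\Theta_1[v]$. What remains is
$$G=\sum_{j\ge0}|D|^{j\alpha}\chi(KD)\big(F_j'-|D|^\alpha\rho_j'\big),\qquad
R=\sum_{j\ge0}|D|^{j\alpha}\chi(KD)R_j .$$
The $q_j$ vanish on $[-\delta,\delta]^2$, so all symbols in $Z$ and $G$ are supported
in $U$. The bounds follow from Lemma \ref{lem:multi}\,(3) and Lemma \ref{lem:flux}.
\end{proof}

\section{Proof of the bilinear estimate}\label{sect:bil}
We keep the setting of Section \ref{sect:prep}.

\begin{proposition}\label{prop:bil}
If $\delta$ is small enough, then
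$$Y_1(v)^2\lesssim\eps^4+\eps^2Y+\eps^{1/2}Y^2+\eps\cF .$$
\end{proposition}

\begin{proof}
Put $B=\eps^4+\eps Y^2+\eps^2\cF$. Let $(\rho,F)$ and $(\tilde\rho,\tilde F)$ be two
pairs from Lemma \ref{lem:flux}. Differentiating
$\int_{x<x'}\rho(x)\tilde\rho^y(x')\,dx\,dx'$ and integrating in time, we find
\begin{equation}\label{eq:mor}
\Big|\iint F\tilde\rho^y-\rho\tilde F^y\Big|\lesssim B .
\end{equation}
For a real cutoff $a$ let
$$q_a=\tfrac12\big(a(\xi_1)a(-\xi_2)+a(-\xi_1)a(\xi_2)\big),
\qquad\text{so that}\quad q_a[v]=|a(D)v|^2.$$
We shall use finitely many cutoffs. They depend on $\alpha$, but not on $\delta$ or
$K$. We choose $\delta$ so that all the resulting symbols lie in $\cQ$.

In each application of \eqref{eq:mor}, one of the two quadratic symbols vanishes on
$[-\delta,\delta]^2$. As only $\sigma=0$ contributes to the integral, Lemma
\ref{lem:multi} applies to all terms of degree at least five. It bounds the following
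by $\eps Y^2$: the terms of degree seven and eight, the terms of degree five away from
singular points, and the terms of degree six away from points where all moduli are
equal. The last case includes the products of two cubic factors, since one of them
has a symbol $b_3$, which is supported in $U$.

\emph{Step 1: Equal frequencies.} Let $\eta\in[10^{-3},6]$, and let $J$ be a short
closed interval around $\eta$ with $2J\cap J=\emptyset$. Let $a=a_0^3$, where
$a_0\ge0$ is smooth, supported in $J$ and equal to $1$ near $\eta$. Put $w=a(D)v$ and
$\bar\xi=\frac12|\xi_1-\xi_2|$. Let $(\rho_0,F_0)$ and $(\rho_1,F_1)$ belong to $q_a$
and $\bar\xi q_a$, with symbols $b_k^0,\phi_k^0$ and $b_k^1,\phi_k^1$. By
\eqref{eq:mor},
\begin{equation}\label{eq:mor2}
\iint F_1\rho_0^y+\rho_0F_1^y-\rho_1F_0^y-F_0\rho_1^y\lesssim B .
\end{equation}

By \eqref{eq:res}, the part of degree four is the integral of
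$(-\xi_{14}\xi_{23}h)[w,\bar w,w^y,\bar w^y]$. On the relevant cube $h-p''(\eta)$
agrees with a symbol of Wiener norm $O(|J|)$, by \eqref{eq:taylor}. With
$X(y)=\|\partial_x(w\bar w^y)\|_2$, this part is therefore at least
$$p''(\eta)X(y)^2-C|J|\sup_{y'}X(y')^2,\qquad C=C(\alpha,\eta).$$
We choose $J$ so that $C|J|\le\frac12p''(\eta)$.

Next consider the terms of degree $2$ in $v$ and degree $k\in\{3,4\}$ in $v^y$. The
terms with $v$ and $v^y$ exchanged are symmetric. The symbol is
\begin{equation}\label{eq:sym}
q_a(\xi_1,\xi_2)\Big((\phi_k^1-\bar\xi\phi_k^0)-\fp\,(b_k^1-\bar\xi b_k^0)\Big)\in\cA^1 .
\end{equation}
Here $\fp$ and $\bar\xi$ are evaluated at $(\xi_1,\xi_2)$, and $b_k,\phi_k$ at the
other $k$ variables. For $k=3$, three frequencies of equal modulus in $J$ cannot
cancel the small number $\xi_{12}$. Hence the singular points with $\sigma=0$ have
$\xi_1=-\xi_2=\pm\xi$ with $\xi\in J$, and up to order the other variables are
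$(\xi,-\xi,0)$ or $\pm(\xi,\xi,-2\xi)$. For $k=4$, the points where all moduli are
equal have $\xi_1=-\xi_2=\pm\xi$, and up to order the other variables are
$(\xi,\xi,-\xi,-\xi)$.

We apply Lemma \ref{lem:sign} to $q=(\bar\xi-\xi)q_a$, for which
$Q'(\xi)=\frac12a(\xi)^2$. It shows that on these lines \eqref{eq:sym} equals $0$ if
$k=3$, and $\frac\gamma{24}\xi^{1-\alpha}a(\xi)^4$ if $k=4$. Let
$$\tilde w=\big(\gamma|D|^{1-\alpha}\big)^{1/6}a_0(D)^2v .$$
The symbol of $\frac12|\tilde w|^2|\tilde w^y|^4$, symmetrized in the first two and in
the last four variables, takes the same values as \eqref{eq:sym} on the lines for
$k=4$. We subtract it from \eqref{eq:sym}.

In both degrees we are left with a symbol which vanishes on the lines in question. By
\eqref{eq:taylor}, near such a line and on $\sigma=0$ it is a sum of terms $\xi_{ij}m$,
where $m\in\cA$ and $\xi_i\approx-\xi_j\approx\pm\xi$. By \eqref{eq:basic} we place the
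pair $(i,j)$, with its derivative, in $L^2$, and one more factor of modulus $\xi$ in
$L^\infty$. The remaining factors form a pair with different moduli if $k=3$, and
three factors in $L^6$ if $k=4$. So these terms are $O(\eps Y^2)$.

Altogether, the terms of degree at least five in \eqref{eq:mor2} equal
$$\frac12\iint\big(|\tilde w|^2|\tilde w^y|^4+|\tilde w|^4|\tilde w^y|^2\big)+O(\eps Y^2).$$
Taking first the supremum in $y$ and then $y=0$, we conclude that
\begin{equation}\label{eq:par}
\sup_y\|\partial_x(w\bar w^y)\|_2^2+\|\tilde w\|_6^6\lesssim B .
\end{equation}
By a finite covering, $\|a(D)v\|_6^6\lesssim B$ for every smooth $a$ supported in
$[10^{-3},6]$.

\emph{Step 2: Different frequencies.} Let $\eta_1\in[\frac14,4]$ and $\eta_2\in[0,5]$
be different. Let $a_j$ be cutoffs to intervals of small length $\iota$ around
$\eta_j$, equal to $1$ near $\eta_j$, with $a_2$ even if $\eta_2=0$. Put
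$w_j=a_j(D)v$ and apply \eqref{eq:mor} to $q_{a_1}$ and $q_{a_2}$. The part of degree
four has the symbol $\fp(\xi_1,\xi_2)-\fp(\xi_3,\xi_4)$. As $\fp\in\cA^1$, this part
equals
$$\big(p'(\eta_1)-p'(\eta_2)\big)\|w_1w_2^y\|_2^2+O(\iota)\sup_{y'}\|w_1w_2^{y'}\|_2^2,$$
and the error is absorbed for small $\iota$.

The terms of degree five and six which are not yet estimated contain a quadratic
factor. At their singular points the repeated modulus is therefore less than $6$. It
is at least $\frac1{400}$, because the symbols belonging to $q_{a_1}$ vanish for
$\max|\xi_j|\le\frac1{80}$. So Step 1 gives $Y_*^2\lesssim B$ in Lemma
\ref{lem:multi}\,(2), and
\begin{equation}\label{eq:trans}
\sup_y\|w_1w_2^y\|_2^2\lesssim B+Y\sqrt B
\lesssim\eps^4+\eps^2Y+\eps^{1/2}Y^2+\eps\cF .
\end{equation}

Finally, we decompose $\psi_+(\xi_1)\psi_-(\xi_2)$ by a finite partition of unity. Near
points $(\eta,-\eta)$ we use \eqref{eq:par}. Near all other points we use
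\eqref{eq:trans}, after conjugating the second factor if necessary.
\end{proof}

\section{An a priori bound}\label{sect:apr}
We now combine the estimates at all scales, using frequency envelopes as in
\cite{T04}. For a positive sequence $(\beta_N)$ let
$$\eps_N=N^{\frac12-\alpha}\beta_N,\qquad\mu_N=N^{-\alpha}\beta_N^2,\qquad
\tau_N=N^{1-\alpha}\sum_{M\ge N}\mu_M .$$
We call $(\beta_N)_{N\ge1}$ \emph{admissible} if for all $N\ge1$
$$\beta_N\le\beta_{2N}\le2^{\frac{3\alpha-1}4}\beta_N,\qquad\tau_N\le\eps_N^{7/4}.$$
In this case $\eps_N$ decreases geometrically.

\begin{proposition}\label{prop:apr}
Let $\ell\ge1$, and let $(\beta_N)$ be admissible, with $\beta_1$ sufficiently small
depending on $\alpha$ and $\ell$. Let $u$ be a smooth solution with
$\|P_{\le N}u_0\|_{L^2}\le\beta_N$ for all $N\ge1$, and let $T\le\beta_1^{-\ell}$. Then
for all $N\ge1$
\begin{equation}\label{eq:cons}
\|P_{\le N}u\|_{L^\infty_tL^2_x}\le\|P_{\le N}u_0\|_{L^2}+C\eps_N^{1/2}\beta_N\le2\beta_N .
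\end{equation}
Moreover, there are $z,g,r$, depending on $N$, such that
\begin{equation}\label{eq:eff}
\begin{gathered}
P_{\le N}\Big((\partial_t-L)(u-z)+\tfrac12\partial_xn_N[u]\Big)=\partial_xg+r,\\
\|z\|_{L^\infty_tL^1_x}+\|g\|_{L^2_tL^1_x}+\|r\|_1\le C\sum_{M\ge N}\mu_M .
\end{gathered}
\end{equation}
The constant $C$ depends only on $\alpha$ and $\ell$.
\end{proposition}

\begin{proof}
\emph{Step 1: The bootstrap.} Put $\beta_N=\beta_1$ for $N<1$. Let $N_0$ be the
largest dyadic number with $\eps_{N_0}\ge\beta_1^{1/2}$, so that
$N_0\sim\beta_1^{1/(2\alpha-1)}\le\beta_1^{1/3}$. For $N\ge N_0$ we have
$\eps_N\lesssim\beta_1^{1/2}$ and $\eps_N^2\le\tau_N\lesssim\eps_N^{7/4}$. In
particular $\sum_{N\ge N_0}\tau_N$ is small. With $W_N=\max\{1,N^{-2\ell}\}$ and a
large constant $A$ we assume
\begin{equation}\label{eq:boot}
\|P_{\le N}u\|_{L^\infty_tL^2_x}\le2\beta_N\quad(N\ge1),\qquad
Y_N(u)\le AW_N\beta_N^2\quad(N\ge\delta_1N_0).
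\end{equation}
We shall improve both constants. Implicit constants do not depend on $A$, and
$\beta_1$ is small depending on $A$.

For large $N$ the improved bounds hold on all of $[0,T]$, by smoothness and $L^2$
conservation. So only finitely many continuous functions of $T$ are involved, and a
continuity argument removes the assumption \eqref{eq:boot}. For $N<N_0$, Bernstein's
inequality gives $Y_N(u)\lesssim T^{1/2}\beta_1^2\ll W_N\beta_1^2$. It remains to
treat $N\ge N_0$.

The scaling \eqref{eq:scale} with $\lambda=N$ moves frequency $N$ to frequency $1$. It
multiplies $L^2_x$ norms by $N^{\frac12-\alpha}$, the quantities $Y_M$ by
$N^{1-2\alpha}$, and the $\mu_M$ by $N^{1-\alpha}$. We refer to this as \emph{working
at scale $N$}. There we write $\eps,\tau,W$ for $\eps_N,\tau_N,W_N$. We then have
$\beta_1=\eps$ and $\sum_{M\ge1}\mu_M=\tau$, and the factors $W_M$ with $M\ge\delta_1$
are $O(W)$. We put $\Lambda=AW\tau$.

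\emph{Step 2: Removing the mean flows.} We define $v_N$ for $N\ge N_0$, and
$Z_M,G_M,R_M$ for $M\ge KN_0$, by downward induction such that
\begin{equation}\label{eq:ZM}
v_N=u-\sum_{M\ge KN}Z_M,\qquad
(\partial_t-L)Z_M=-\tfrac12\partial_x\Theta_M[v_M]+\partial_xG_M+R_M .
\end{equation}
For $M>M_*$ we put $Z_M=G_M=0$ and $R_M=\frac12\partial_x\Theta_M[u]$. As $u$ is
smooth, we can choose $M_*$ so large that
\begin{equation}\label{eq:R}
\|R_M\|_1\le W_M^2\eps_M\mu_M
\end{equation}
for $M>M_*$. No constant will depend on $M_*$. For $M\le M_*$ we apply Lemma
\ref{lem:Z} to $v_M$ at scale $M$, with the forcing
$$f_M=(\partial_t-L)v_M+\tfrac12\partial_xn_M[v_M].$$
Then $Z_M$ has spectrum in $\{|\xi|\le2M/K\}$. With $H_M$ the rescaled version of $H$,
$$Z_M\preceq e_M:=M^{-\alpha}|H_Mv_M|^2 ,$$
provided that $v_M$ satisfies the smallness condition of Section \ref{sect:prep}.

Let $E_M=M^{-\alpha}|P_Mu|^2$. An \emph{$N$-weight} is a function
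$d=\sum_{M\ge\delta_1KN}\nu_M*E_M$, where the $\nu_M$ are positive measures of mass at
most one. The $N$-weights form a convex, translation invariant set, and
$\|d\|_{L^\infty_tL^1_x}\lesssim N^{\alpha-1}\tau_N$. We claim that for all such
measures $\nu_M$ there is an $N$-weight $d$ with
\begin{equation}\label{eq:dom}
\sum_{M\ge KN}\nu_M*e_M\le C_1d,\qquad\text{and hence}\qquad|u-v_N|\lesssim C_1d
\end{equation}
for a possibly different $N$-weight $d$.

Suppose that this holds at all scales $M>N$. By Bernstein's inequality, at scale $M$
we have $\|P_{\le K_1}v_M\|_{L^\infty_tL^2_x}\lesssim\eps_M+C_1\tau_M\lesssim\eps_M$,
which is the required smallness. Also
$\|H_M(u-v_M)\|_\infty\lesssim C_1M^\alpha\tau_M$. Therefore
$$e_M\lesssim\sum_{\delta_1M\le M'\le K_1M}E_{M'}+C_1^2\tau_Md^{(M)}$$
with an $M$-weight $d^{(M)}$. Summation over $M\ge KN$ gives \eqref{eq:dom} with the
constant $C(1+C_1^2\sum\tau_M)$. This is at most $C_1$ if we take $C_1=2C$.

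\emph{Step 3: Comparison of $v_N$ and $u$.} We work at scale $N$ and write $v$ for the
rescaled $v_N$. The letter $d$ denotes a $1$-weight which may change from line to
line, and $\bar d=\lb x\rb^{-2}*d$. Let $V$ be $u$ or any $v_{N'}$ with $N'\ge1$, and
let $C$ be a fixed dyadic constant. By \eqref{eq:dom},
\begin{equation}\label{eq:uV}
|P_{\le C}(u-V)|\lesssim\bar d .
\end{equation}
For $M\ge1$ and $M'\le M/32$, \eqref{eq:boot} gives
\begin{equation}\label{eq:E}
\iint E_M|P_{\le M'}u^y|^2+\iint E_M^3\lesssim(AW\mu_M)^2 .
\end{equation}
We deduce that
\begin{equation}\label{eq:d}
\|\bar d\|_\infty\lesssim\tau,\qquad
\iint\bar d\,|P_{\le32}u^y|^2+\iint\bar d^{\,3}\lesssim\Lambda^2 .
\end{equation}
Only the last term needs comment. Expand it into terms with indices
$M_1\le M_2\le M_3$. If $M_1>M_3/32$, use H\"older's inequality and \eqref{eq:E}.
Otherwise the middle factor is $O(\mu_{M_2})$ in $L^\infty$, and the integral of the
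other two is $O(M_1^{-\alpha}(AW\mu_{M_3})^2)$ by \eqref{eq:E}. Both bounds sum to
$O(\Lambda^2)$.

It follows from \eqref{eq:d} that
\begin{equation}\label{eq:small}
\|\bar d\,P_{\le32}u^y\|_2+\|\bar d^{\,2}\|_2+\|\bar d\|_6^3
\lesssim\tau^{1/2}\Lambda\lesssim AW\eps^{21/8}.
\end{equation}
We also have
\begin{equation}\label{eq:dV}
\|\bar d\,P_{\le C}V^y\|_2\lesssim AW\eps^2 .
\end{equation}
Indeed, by \eqref{eq:uV} and \eqref{eq:small} it suffices to consider
$(P_{\le C}-P_{\le32})u$. The part of $\bar d$ with $M\ge32C$ contributes
$O(\tau^{1/2}\Lambda)$ by \eqref{eq:E}. For the finitely many other $M$ we use
\eqref{eq:boot} and $L^3\cdot L^6\subset L^2$.

Let $Y$ be the quantity of Section \ref{sect:prep} for $v$. From \eqref{eq:boot},
\eqref{eq:uV}, \eqref{eq:small} and \eqref{eq:dV} we obtain
\begin{equation}\label{eq:comp}
Y\lesssim AW\eps^2,\qquad Y_1(u)\lesssim Y_1(v)+AW\eps^{21/8}.
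\end{equation}
These bounds hold at every scale $N\ge N_0$.

\emph{Step 4: The forcing.} We stay at scale $N$, and assume \eqref{eq:R} at all
higher scales. Let $N'\ge1$ and $M=KN'$. We have $v_{N'}=v_{2N'}-Z_M$ and
$n_{N'}=n_{2N'}-\Theta_M$. Also $n_{N'}=1$ if one of its arguments lies in the spectrum
of $Z_M$. So \eqref{eq:ZM} gives $f_{N'}-f_{2N'}=\partial_xg_M-R_M$ with
\begin{equation}\label{eq:g}
g_M=-G_M+\tfrac12\sum_{M<M'<KM}\Theta_M[Z_{M'},v_M+v_{2N'}]
-\tfrac12Z_M\,(v_{N'}+v_{2N'}).
\end{equation}
As $f_{N'}\to0$ for $N'\to\infty$, the function $v$ solves \eqref{eq:v} with
$$f'=-\sum_{M\ge K}R_M,\qquad f''=\partial_x\sum_{M\ge K}g_M,\qquad
\|f'\|_1\le W^2\eps\tau .$$

To estimate $g_M$, let $M\le M'\le KM$, let $V=v_{N''}$ with $N''\ge N'$, and let $m$
have bounded Wiener norm. We claim that
\begin{equation}\label{eq:claim}
\big|m[Z_{M'},P_{\le256M'/K}V]\big|\le\Phi\sqrt e,\qquad
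\|\Phi\|_2\lesssim AW\mu_M,\quad e\preceq e_{M'} .
\end{equation}
Since $Z_{M'}\preceq e_{M'}$, it suffices by the Cauchy-Schwarz inequality to show that
$$\iint e_{M'}|P_{\le256M'/K}V^y|^2\lesssim(AW\mu_M)^2 .$$
If $V=v_{M'}$, this follows from \eqref{eq:comp} at scale $M'$, because
$256/K\le\delta_1/32$. The difference $V-v_{M'}$ is handled by \eqref{eq:uV} and
\eqref{eq:dV} at scale $N'$, which is comparable to $M$ and $M'$. This proves
\eqref{eq:claim}.

Split $g_M=g_M'+g_M''$, where
$$g_M''=-\tfrac12Z_M\,(1-P_{\le256N'})(v_{N'}+v_{2N'}).$$
A term of the sum in \eqref{eq:g} vanishes unless $M\le8M'/K$, and its second argument
has frequency at most $3M\le24M'/K$. So all terms of $g_M'$ other than $G_M$ are of the
form \eqref{eq:claim}. The term $G_M$ obeys the same bound with $M'=M$, by Lemma
\ref{lem:Z} and \eqref{eq:comp}. Summing in $M$ with the Cauchy-Schwarz inequality and
\eqref{eq:dom}, we get
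\begin{equation}\label{eq:gsum}
\sum_{M\ge K}|g_M'|\le\Phi\sqrt d,\qquad\|\Phi\|_2\lesssim\Lambda .
\end{equation}
After applying $P_{\le C}\partial_x$ to $\sum g_M'$, the same bound holds with $\bar d$
in place of $d$.

The spectrum of $g_M''$ lies in $\{|\xi|\ge254N'\}$. Hence $P_{\le32}g_M''=0$, and
$P_{\le K_1}g_M''\ne0$ only for boundedly many $M$. These terms are $O(AW\eps^2)$ in
$L^2$ by \eqref{eq:uV} and \eqref{eq:dV}. Thus $\|P_{\le K_1}f''\|_2\lesssim\Lambda$. By
\eqref{eq:gsum}, the last term in \eqref{eq:F} is at most a constant times
$$\Lambda\sup_y\Big(\iint\bar d\,|P_{\le32}v^y|^2+\|\bar d\|_3\|Hv\|_6^4\Big)^{1/2}
\lesssim\Lambda^2 ,$$
where we used \eqref{eq:uV}, \eqref{eq:d} and \eqref{eq:comp}. Altogether,
\begin{equation}\label{eq:YF}
Y^2+\cF\lesssim\Lambda^2\lesssim A^2W^2\eps^{7/2}.
\end{equation}
At scale $N$, the bound \eqref{eq:R} for $R_N$ reads $\|R_N\|_1\le W^2\eps^3$. It follows
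from \eqref{eq:YF} and Lemma \ref{lem:Z}. By downward induction, \eqref{eq:R} and
\eqref{eq:YF} hold at all scales.

\emph{Step 5: Conclusion.} Proposition \ref{prop:bil}, \eqref{eq:comp} and
\eqref{eq:YF} give
$$Y_1(u)\lesssim\big(A^{1/2}+A\eps^{1/4}\big)W\eps^2 .$$
For large $A$ and small $\beta_1$ this improves the second bound in \eqref{eq:boot}. We
now fix $A$.

Let $N\ge1$, so that $W=1$. Apply Lemma \ref{lem:flux} with
$q=\chi(\xi_1)\chi(\xi_2)$. Then $\int\rho\,dx=\|P_{\le1}v\|_{L^2}^2+O(\eps^3)$, and
$\|R\|_1\lesssim\eps^3$. Since $\|P_{\le1}(u-v)\|_{L^\infty_tL^2_x}\lesssim\tau$, we
obtain \eqref{eq:cons}. This improves the first bound in \eqref{eq:boot}.

For \eqref{eq:eff} take $z=u-v$ and $r=P_{\le1}f'$, and put
$$g=P_{\le1}\sum_{M\ge K}\Big(g_M'+\tfrac12n[Z_M,v_{M/K}+v_{2M/K}]\Big).$$
The identity holds because the second terms in this sum telescope to
$\frac12(n[u]-n[v])$. After applying $P_{\le1}$ they are of the form \eqref{eq:claim}.
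So $g$ obeys \eqref{eq:gsum}. We undo the scaling and put
$\mu=\sum_{M\ge N}\mu_M\le1$. Then
$\|g\|_{L^2_tL^1_x}\le\|\Phi\|_2\|d\|_{L^\infty_tL^1_x}^{1/2}\lesssim\mu^{3/2}$. The
bounds for $z$ and $r$ follow from \eqref{eq:dom} and \eqref{eq:R}.
\end{proof}

\section{Proof of the main results}\label{sect:proofs}
Let $-\frac\alpha2\le s<0$ and $\kappa=\min\{|s|,\frac{\alpha-1}{32}\}$. For
$u_0\in H^s$ and $N\ge1$ put $a_N=N^s\|P_{\le N}u_0\|_{L^2}$ and
$$c_N[u_0]=N^{-\kappa}\|a\|_{\ell^2}+\sup_{M\ge1}\min\Big\{\frac MN,\frac NM\Big\}^\kappa a_M .$$
Then $c_1\sim\|c\|_{\ell^2}\sim\|u_0\|_{H^s}$ and
$2^{-\kappa}\le c_{2N}/c_N\le2^\kappa$. The map $u_0\mapsto c[u_0]$ is continuous from
$H^s$ to $\ell^2$.

For small $u_0\ne0$ the sequence $\beta_N=N^{-s}c_N$ is admissible. Indeed, we have
$\mu_N\le c_N^2$ and $\eps_N\le N^{(1-\alpha)/2}$, and
$\tau_N\lesssim N^{2\kappa}\eps_N^2\le\eps_N^{15/8}$. The sequence remains admissible if
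a small positive constant is added to it.

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Let $\varrho=\alpha+s-\frac12\ge\frac{\alpha-1}2$. For $\lambda\ge1$,
$$\lambda^{\frac12-\alpha}\|u_0\|_{H^s}\le\|u_{(\lambda)}(0)\|_{H^s}
\le\lambda^{-\varrho}\|u_0\|_{H^s},$$
and likewise at later times. Choose $\ell$ with $\ell\varrho/2\ge1+\alpha+1/\theta$, and
let $\lambda=C\lb T\rb^\theta(1+\|u_0\|_{H^s})^{2/\varrho}$ with $C$ large. The sequence
belonging to $u_{(\lambda)}(0)$ has $\beta_1\le\lambda^{-\varrho/2}$, so that
$\lambda^{1+\alpha}T\le\beta_1^{-\ell}$. By \eqref{eq:cons},
$\|u_{(\lambda)}(t)\|_{H^s}\lesssim\|u_{(\lambda)}(0)\|_{H^s}$ on
$[0,\lambda^{1+\alpha}T]$. Hence $\|u(t)\|_{H^s}\lesssim\lambda^{|s|}\|u_0\|_{H^s}$ on
$[0,T]$, which implies \eqref{eq:apriori}.
\end{proof}

The same scaling shows that, for given $T$ and a given bounded set of data, we may
always assume that Proposition \ref{prop:apr} applies on $[0,T]$.

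\begin{proof}[Proof of Theorem \ref{thm:global}]
We have $s>-\frac\alpha2$. By Theorem \ref{thm:apriori}, smooth solutions with data in
a ball of $H^s$ stay in a fixed ball up to time $T$. So a fixed number of applications
of the local theorem of \cite{AL24} proves (1).

For (2) we use \eqref{eq:eff} with $N=1$. The term $P_{\le1}n_1[u]$ is bounded in
$L^\infty_tL^1_x$, because its symbol has compact support. By Duhamel's formula,
$\widehat u(t,\xi)-e^{itp(\xi)}\widehat u_0(\xi)$ is bounded for $|\xi|\le1$ and
$t\le T$, in terms of $T$ and $\|u_0\|_{H^s}$. As $\omega<\frac12$, we obtain an a priori
bound in $H^{(s,\omega)}$ for Schwartz data. These data are dense, and we iterate the
local theorem of \cite{H05}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
(1) Let $u_j$ be smooth solutions with $u_j(0)\to u_0$ in $H^s$. By a diagonal argument
it suffices to work on $[0,T]$. The sequences $c[u_j(0)]$ converge in $\ell^2$. Hence,
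uniformly in $j$,
\begin{equation}\label{eq:tails}
\|(1-P_{\le N})u_j\|_{L^\infty_tH^s}\to0,\qquad\sum_{M\ge N}\mu_M\to0\qquad(N\to\infty).
\end{equation}
For $N_1\le N/2$, \eqref{eq:eff} gives
$$\|P_{\le N_1}(u_j(t)-u_j(t'))\|_{L^2}\le C_{N_1}\sum_{M\ge N}\mu_M+C_{N,T}|t-t'|^{1/2}.$$
So the $u_j$ are equicontinuous in $H^s$. A subsequence converges weakly in $H^s$,
uniformly in $t$, to some $u\in C([0,T],H^s)$ which satisfies \eqref{eq:apriori}. For
each $N$, $P_{\le N}u_j\to P_{\le N}u$ boundedly and pointwise.

It remains to prove convergence in $L^2_{\rm loc}$. Let $\zeta$ be a function whose
derivative is a positive Schwartz function with spectrum in $[-1,1]$. We subtract
\eqref{eq:eff} from the equation and test with $\zeta$. This gives
\begin{equation}\label{eq:ls}
\Big|\iint\zeta'\big(u_j^2-n_N[u_j]\big)\Big|\le C_T\sum_{M\ge N}\mu_M ,
\end{equation}
and likewise for all translates of $\zeta$. For $|\sigma|\le N$ we have
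$n_N=\chi(\frac{\xi_1-\xi_2}{KN})$. So $\iint\zeta'n_N[u_j]$ involves only bounded
frequencies, is bounded in $j$, and converges to $\iint\zeta'n_N[u]$. Taking $N=1$, we
see that the $u_j$ and $u$ are bounded in $L^2([0,T]\times[x,x+1])$, uniformly in $x$.

In these integrals $n_N[u]$ may be replaced by $\int u^yu^{-y}k_N(y)\,dy$, where $k_N$ is
a Schwartz approximate identity. Therefore $\iint\zeta'n_N[u]\to\iint\zeta'u^2$ as
$N\to\infty$. With \eqref{eq:ls} and \eqref{eq:tails} we get
$\iint\zeta'u_j^2\to\iint\zeta'u^2$. Together with weak convergence, this gives
$u_j\to u$ in $L^2(\zeta'dx\,dt)$. So $u$ is a weak solution.

(2) We combine weak-strong uniqueness with a category argument; compare \cite{G26} for
the Euler equations. Let $u_0\in H^\infty$ and $\tilde u=\cS(u_0)$, and let $u_j,u$ be as
in (1). After scaling we may apply \eqref{eq:cons} with
$\beta_N=\|u_0\|_{L^2}+N^{-s}c_N[u_j(0)-u_0]$. This yields
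\begin{equation}\label{eq:L2}
\limsup_{N\to\infty}\ \limsup_{j\to\infty}\|P_{\le N}u_j\|_{L^\infty_tL^2_x}\le\|u_0\|_{L^2}.
\end{equation}
In particular $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}=\|\tilde u(t)\|_{L^2}$. Testing the equation
for $u$ with $\tilde u$ gives
$\frac d{dt}\int u\tilde u=\frac12\int\tilde u_x(u-\tilde u)^2$. Hence
$$\|u(t)-\tilde u(t)\|_{L^2}^2\le\int_0^t\|\tilde u_x\|_{L^\infty}\|u-\tilde u\|_{L^2}^2\,dt',$$
and $u=\tilde u$ by Gronwall's lemma. Now \eqref{eq:L2} and the uniform weak convergence
show that
$$\limsup_{j\to\infty}\|P_{\le N}(u_j-\tilde u)\|_{L^\infty_tL^2_x}\to0\qquad(N\to\infty).$$
With \eqref{eq:tails} we get $u_j\to\tilde u$ in $C([0,T],H^s)$. As this applies to every
subsequence, $\cS:H^\infty\to C(\R,H^s)$ is continuous for the topology of $H^s$.

Let $\mathcal G$ be the set of points of $H^s$ at which the oscillation of $\cS$ is zero.
It is a $G_\delta$ set and contains $H^\infty$. Since $C(\R,H^s)$ is a complete metric
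space, $\cS$ extends continuously to $\mathcal G$. By (1), the values of the extension
are weak solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ill}]
The mechanism is the creation of a mean flow, as in \cite{C26} for the Korteweg-de Vries
equation. By density we may assume $u_0\in H^\infty$. Take $\zeta,\zeta_0\in C_0^\infty$
with $\zeta_0\ne0$ and $\zeta'=1$ on the support of $\zeta_0$. For large $N$ let $u$ be
the smooth solution with
$$u(0)=u_0+N^{\alpha/2}\log N\,\cos(Nx)\,\zeta_0(x).$$
Then $u(0)\to u_0$ in $H^s$. With $\mathcal M=N^\alpha\log^2N$ we have
$\|u(t)\|_{L^2}^2\sim\mathcal M$ and $\int\zeta'u(0)^2\gtrsim\mathcal M$.

By the Gagliardo-Nirenberg and Young inequalities,
$$\|u\|_{L^3}^3\le\||D|^{\alpha/2}u\|_{L^2}^2+C\mathcal M^{\frac{3\alpha-1}{2\alpha-1}}.$$
As $\mathcal M\le N^{2\alpha-1}$, conservation of energy gives
$\|u(t)\|_{H^{\alpha/2}}^2+\|u(t)\|_{L^3}^3\lesssim N^\alpha\mathcal M$. Since
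$|p(\xi)-p(\eta)|\lesssim\lb\xi-\eta\rb^2\lb\xi\rb^{\alpha/2}\lb\eta\rb^{\alpha/2}$, it
follows that
$$\Big|\frac d{dt}\int\zeta'u^2\Big|
=\Big|\int u\,[\zeta',L]u+\frac23\int\zeta''u^3\Big|\lesssim N^\alpha\mathcal M .$$
Hence $\int\zeta'u^2\gtrsim\mathcal M$ up to the time $t_N=cN^{-\alpha}$, where $c>0$ is
small. Finally,
\begin{align*}
\int\zeta u(t_N)&=\int\zeta u(0)+\int_0^{t_N}\!\!\int\Big(\tfrac12\zeta'u^2-u\,L\zeta\Big)\\
&\ge c'\log^2N-C-Ct_N\mathcal M^{1/2},
\end{align*}
and this tends to infinity.
\end{proof}

\end{document}
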